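\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dep}{\operatorname{dp}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fdem}{\hfill$\Box$}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf THE CRITICAL MOMENT}
\centerline{\bf FOR STIFFNESS OF AFFINE RANDOM WALKS ON THE TORUS}
\bigskip

{\bf Summary}

Let $\mu$ be a probability distribution on the group of affine maps
$x\mapsto Ax+u$, $A\in\SL_d(\Z)$, of the torus $\T^d$. Suppose that the linear
parts generate a Zariski dense subgroup of $\SL_d$. It is known that, when
$\ln\|A\|$ is integrable, every ergodic $\mu$-stationary measure is the Haar
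measure or is uniform on a finite orbit. We prove that a moment of order $1/2$
of $\ln\|A\|$ is sufficient. This exponent is optimal: in every dimension
$d\ge2$, we construct a walk having all moments of order $p<1/2$ and a
stationary measure which is not invariant. The classification also holds
whenever $\ln\|A\|$ is in the domain of attraction of a stable law, however
small its index.

\bigskip
{\bf I. STATEMENT OF THE RESULT}

Let $d\ge2$ and $\T^d=\R^d/\Z^d$. The supremum norm of $\R^d$ and the
corresponding distance to $0$ in $\T^d$ are both denoted by $|\cdot|$. For a
matrix $A$ we put $\|A\|=\max_i\sum_j|A_{ij}|$. The {\it size} of
$A\in\SL_d(\Z)$ is
$$N(A)=\ln\|A\|\ge0 .$$
Let $G$ be the group of the maps $x\mapsto Ax+u$ of $\T^d$, where
$A\in\SL_d(\Z)$ and $u\in\T^d$. Let $g_n:x\mapsto A_nx+u_n$, $n\ge1$, be
independent random elements of $G$ with distribution $\mu$. We write $\bar\mu$
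for the distribution of $A_1$, and
$$W_n=A_1\cdots A_n,\qquad N_1=N(A_1).$$
The algebraic hypothesis is the {\bf density condition}

$({\cal Z})$ \quad {\it the group $\Gamma$ generated by the support of
$\bar\mu$ is Zariski dense in $\SL_d$.}

A probability measure $\nu$ on $\T^d$ is {\it stationary} if
$\nu=\int g\nu\,d\mu(g)$. It is {\it ergodic} if it is extremal among stationary
probability measures. Let $H$ be the closed subgroup of $G$ generated by the
support of $\mu$. Following Furstenberg \cite{fu}, the walk is called
{\it stiff} if every stationary measure is $H$-invariant. The following theorem
determines the exponents $p$ for which $\E[N_1^p]<+\infty$ implies stiffness.

{\bf Theorem I.} {\it {\bf (A)} Assume $({\cal Z})$ and one of the following
two conditions:

(i) $\P[N_1>t]=O(t^{-1/2})$ as $t\to+\infty$;

(ii) there exists $L>1$ such that $\P[N_1>Lt]\le\frac12\P[N_1>t]$ for all
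large $t$.

Then every ergodic stationary measure is either the Haar measure of $\T^d$ or
the uniform measure on a finite $H$-orbit. In particular the walk is stiff.

{\bf (B)} For every $d\ge2$, there exist an irrational number $\theta$ and a
symmetric distribution $\mu$ of finite entropy, whose support generates the
group $\{x\mapsto Ax+\theta v:A\in\SL_d(\Z),\ v\in\Z^d\}$, such that
$$\E[N_1^p]<+\infty\quad\mbox{for every } 0<p<1/2$$
and the walk is not stiff. More precisely, there is a non-atomic stationary
measure $\nu$ such that $g_1\cdots g_n\nu$ converges a.s.\ to a Dirac mass.}

Condition {\it (i)} holds if $\E[N_1^{1/2}]<+\infty$. Thus, under $({\cal Z})$,
{\it a moment of order $p$ guarantees stiffness if and only if $p\ge1/2$.}
Condition {\it (ii)} holds if the tail of $N_1$ varies regularly with a negative
index. Hence (A) covers the domains of attraction of all stable laws, those of
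index $2$ falling under {\it (i)}.

Let us recall what was known. For linear walks ($u_n=0$), Furstenberg's
stiffness problem was solved by Bourgain, Furman, Lindenstrauss and Mozes
\cite{bflm} under an exponential moment, and by Benoist and Quint \cite{bq1} for
finite supports. The theorem of \cite{bq2} on homogeneous spaces contains the
conclusion of (A) for compactly supported $\mu$. For finite supports, He, Lakrec
and Lindenstrauss \cite{hll} proved quantitative equidistribution. The role of
the moment hypothesis is one of the questions left by this theory, see
\cite{bq3}. The works of Eskin and Lindenstrauss \cite{el} and of B\'enard and
de Saxc\'e \cite{bs} reduced it to $\E[N_1]<+\infty$, which is, to our
knowledge, the best previous condition for affine walks. For the related
property of non-escape of mass in the space of lattices, P\'eneau and Sert
\cite{ps} showed that no moment of order $p<1$ suffices.

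Recently, Frisch and Vigdorovich \cite{fv} proved that linear walks are stiff
without any moment hypothesis. They also announce two negative results, with
proofs deferred to a paper in preparation. First, for any irrational $\theta$,
the group in (B) carries a non-stiff walk. Second, a linear walk issued from an
irrational point may converge to $0$. No moment is claimed for these examples.
So the critical exponent for affine walks could have been any number in $[0,1]$.

As in \cite{bq1}, the crux is to prevent two distinct points from coalescing.
Their difference follows the linear walk, so we must show that this walk is
repelled from $0$. With a first moment this is done by a drift function. Such an
argument is not available here, since one large matrix can send a point around
the torus and back very close to $0$. We compare instead the product $W_n$ with
shorter products. In Section II we show that, if $W_nx$ is within $e^{-D}$ of
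$0$, then a factor $h$ of size somewhat less than $D$ can be deleted, and that
this increases $D$ by about $N(h)$. In Section III we delete the factors from the
smallest to the largest, and obtain the repulsion.

Here is an informal explanation of the exponent. Suppose that the sizes take
widely spaced values $L_k$ with probabilities $1/T_k$. Just before time $T_{k+1}$,
deleting the factors of size $L_{k-1}$ gives $D\approx T_{k+1}L_{k-1}/T_{k-1}$.
The process stops only if $L_k$ exceeds this number. If this happens for all $k$,
then $L_k$ is at least of order $T_kT_{k+1}\ge T_k^2$. In Section IV, an
arithmetic construction produces a walk which is attracted to $0$ and nearly
achieves this bound. Theorem I is deduced in Section V, where we use the linear
stiffness theorem of \cite{fv}.

\bigskip
{\bf II. DELETION OF A FACTOR}

{\bf II.1. Preliminaries.} In Sections II and III the hypotheses of (A) are in
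force. Replacing $\mu$ by $\frac12(\mu+\delta_{\rm id})$ changes neither these
hypotheses nor the stationary measures. So we assume that $\bar\mu$ charges the
identity matrix. Under {\it (i)} as well as under {\it (ii)}, there is
$\alpha\in\,]0,1[$ such that
\begin{equation}\label{tail}
\P[N_1>t]\le t^{-\alpha}\quad\mbox{for all large }t .
\end{equation}
For $x\in\T^d$, the number $\dep(x)=-\ln|x|\in\,]0,+\infty]$ is called the
{\it depth} of $x$. For $A,A'\in\SL_d(\Z)$ we have
\begin{equation}\label{size}
\begin{gathered}
N(AA')\le N(A)+N(A'),\qquad N(A^{-1})\le2dN(A),\\
\dep(Ax)\le\dep(x)+2dN(A).
\end{gathered}
\end{equation}
For the second inequality, observe that either $A$ is a signed permutation
matrix, or $\|A\|\ge2$ and $\|A^{-1}\|\le d\|A\|^{d-1}$. The third one follows
from $|x|\le\|A^{-1}\|\,|Ax|$.

We use two theorems on a finite set $F\subset\SL_d(\Z)$ generating a Zariski
dense group $\langle F\rangle$.

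-- {\it Strong approximation} \cite{mvw}: the closure of $\langle F\rangle$ in
$\SL_d(\widehat\Z)$ has finite index.

-- {\it Expansion} (Bourgain and Varj\'u \cite{bv}, Theorem 1): the Cayley graphs
of the reductions of $\langle F\rangle$ modulo $q$, $q\ge1$, with respect to
$F\cup F^{-1}$, form a family of expanders.

The support of $\bar\mu$ contains such a set $F$. Indeed, as $F$ increases to
this support, the identity component of the Zariski closure of
$\langle F\rangle$ stabilizes. Its final value is normalized by $\Gamma$, and it
is non-trivial because $\Gamma$ has an element of infinite order. So it is
$\SL_d$. By strong approximation, we can enlarge $F$ so that it contains the
identity and $\langle F\rangle$ has the same image $\Gamma_q$ as $\Gamma$ in
every $\SL_d(\Z/q\Z)$. The index of $\Gamma_q$ is bounded.

Let $s_0=\max_FN$. For $s_0\le s\le+\infty$, let $\mu_s$ be $\bar\mu$ conditioned
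on $[N\le s]$. By expansion, there is $\varepsilon_0>0$ such that, for all $q$,
every unit vector $f\in\ell^2(\Gamma_q)$ with zero mean satisfies
$\|Af-f\|_2\ge\varepsilon_0$ for some $A\in F$. Then
$\|Af+f\|_2^2\le4-\varepsilon_0^2$. Since $\mu_s\ge\bar\mu$ on $F$, convolution
by $\mu_s$ has norm at most $\lambda$ on functions with zero mean, where
$\lambda\in\,]0,1[$ depends neither on $q$ nor on $s$. Therefore
\begin{equation}\label{gap}
\Bigl|\mu_s^{*r}[A\bmod q\in E]-\frac{\#E}{\#\Gamma_q}\Bigr|
\le\lambda^r(\#E)^{1/2}\qquad(E\subset\Gamma_q).
\end{equation}
Letting $q\to+\infty$, we see in particular that the atoms of $\bar\mu^{*r}$ have
mass at most $\lambda^r$.

{\bf II.2. Additive subgroups of matrices.} We denote by $M_d(\Z)$ the additive
group of integer matrices, and by $(E_{ij})$ its canonical basis.

{\bf Lemma II.1.} {\it Let $\ell:M_d(\Z)\to\Z/q\Z$ be a surjective homomorphism.
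The proportion of $A\in\SL_d(\Z/q\Z)$ such that $\ell(A)=0$ is at most
$2q^{-1/2}$.}

{\bf Proof.} Write $\ell(A)=\tr(AY)$ and suppose first that $q=p^k$ with $p$
prime. Some column $y$ of $Y$, say the $i$-th one, is non-zero modulo $p$. For
$j\ne i$,
$$\ell\bigl(({\rm Id}+tE_{ij})A\bigr)=\ell(A)+t\,(Ay)_j .$$
This vanishes for a proportion at most $\gcd((Ay)_j,q)/q$ of the values of $t$.
If $A$ is uniform, then $Ay$ is uniform among the vectors which are non-zero
modulo $p$. So, for $m\le k$, $p^m$ divides $(Ay)_j$ with probability at most
$p^{-m}$. The required proportion is thus at most $(k+1)/q$. For general $q$, the
Chinese remainder theorem gives the bound $\tau(q)/q$, where
$\tau(q)\le2\sqrt q$ is the number of divisors of $q$. \fdem

Let us say that a random element $\gamma$ of $\Gamma$ is
{\it $\varepsilon$-mixing} if, for every subgroup $\Lambda$ of $M_d(\Z)$,

(M1) \ $\P[\gamma\in\Lambda]\le\varepsilon$ when $\Lambda$ has infinite index;

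(M2) \ $\P[\gamma a\in\Lambda]\le\P[\gamma a'\in\Lambda]+\varepsilon$ for all
$a,a'\in\Gamma$ when $\Lambda$ has finite index.

{\bf Proposition II.1.} {\it There exists $c\in\,]0,1[$ such that, for all large
$r$ and all $s\ge s_0$, a random element $\gamma$ with distribution $\mu_s^{*r}$
is $\exp(-r^c)$-mixing.}

{\bf Proof.} Put $R=\lambda^{-r/d^2}$. By (\ref{gap}) and Lemma II.1, there is
$c_1>0$ such that, for large $r$,
\begin{equation}\label{medium}
\P[\ell(\gamma)=0]\le e^{-c_1r}\quad\mbox{if }\ell:M_d(\Z)\to\Z/q\Z
\mbox{ is onto and }R^{1/2}\le q\le R .
\end{equation}
A subgroup of infinite index lies in the kernel of a homomorphism onto $\Z$. On
reducing modulo $\lfloor R\rfloor$, we get (M1) with the bound $e^{-c_1r}$.

Now let $M_d(\Z)/\Lambda$ be finite, with exponent $q$. If $q\le R$, then by
(\ref{gap}) both probabilities in (M2) are within $\lambda^{r/2}$ of the same
number. Suppose $q>R$. We shall show that $\P[\gamma a\in\Lambda]$ is small. For
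every divisor $q'$ of $q$, some homomorphism onto $\Z/q'\Z$ vanishes on
$\Lambda a^{-1}$. If $q$ has a divisor in $[R^{1/2},R]$, we conclude by
(\ref{medium}). Otherwise $q$ has a prime divisor $p>R^{1/2}$, and we have to
bound $\P[\ell(\gamma)=0]$ for a non-zero linear form $\ell$ modulo $p$.

As in \cite{bg}, we lift a congruence between small integers to an equality. Put
$m=\lfloor r^{\alpha/4}\rfloor$ and $s'=\min(s,r^{1/2})$. Among the $r$ factors
of $\gamma$, fix at least $r^{1/2}$ disjoint groups of $m$ consecutive factors.
By (\ref{tail}), each group has probability at least $1/2$ of containing only
factors of size at most $s'$. So there is such a group, except with probability
$2^{-\sqrt r}$. Condition on the position of the first one and on all the
factors outside it. Then $\gamma=b\gamma_0b'$, where $b,b'$ are fixed, $\gamma_0$
has distribution $\mu_{s'}^{*m}$, and $N(\gamma_0)\le r^{3/4}$.

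The determinant of $d^2$ values of $\gamma_0$, viewed as vectors of $\Z^{d^2}$,
has modulus at most $(d^2)!\exp(d^2r^{3/4})<p$. If these values satisfy
$\ell(b\gamma_0b')=0$, it is divisible by $p$, hence zero. The values of
$\gamma_0$ satisfying this equation therefore lie in a subgroup of infinite
index, and they have probability at most $e^{-c_1m}$. Any $c<\alpha/4$ is
suitable. \fdem

{\bf II.3. The deletion inequality.}

{\bf Lemma II.2.} {\it Let $h\in\SL_d(\Z)$, $t\in\R$ and $0<\delta<1/(2\|h\|)$.
If $\dist(h_{jk}t,\Z)\le\delta$ for all $j,k$, then
$\dist(t,\Z)\le d\delta/\|h\|$.}

{\bf Proof.} Let $n_{jk}\in\Z$ be within $\delta$ of $h_{jk}t$. The integers
$h_{jk}n_{j'k'}-h_{j'k'}n_{jk}$ have modulus at most $2\|h\|\delta<1$, so they
vanish. As the entries of $h$ have no common divisor, $(n_{jk})=nh$ with
$n\in\Z$. Hence $|h_{jk}(t-n)|\le\delta$ for all $j,k$. Some $|h_{jk}|$ is at
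least $\|h\|/d$. \fdem

{\bf Theorem II.1.} {\it There is a constant $C_d\ge1$ with the following
property. Let $\gamma,\gamma'$ be independent and $\varepsilon$-mixing, with
sizes bounded by $\beta\ge1$, and put $w=C_d\beta$. Then, for $U,h\in\Gamma$,
$x\in\T^d$ and $D\ge N(h)+w$,}
$$\P\bigl[\dep(U\gamma h\gamma'x)\ge D\bigr]\le
\P\bigl[\dep(U\gamma\gamma'x)\ge D+N(h)-w\bigr]+2\varepsilon .$$

{\bf Proof.} Put $\delta=e^{-D}$, $B=e^\beta$ and $B_1=(d^4)!\,B^{2d^4}$. Choose
$C_d$ so that $e^w>2d^2B^2B_1$ for all $\beta\ge1$. Then
\begin{equation}\label{small}
2d^2B^2B_1\|h\|\delta<1 .
\end{equation}
We may assume that the left-hand probability exceeds $2\varepsilon$. The values
$a$ of $\gamma$ for which $\P[\,|Uah\gamma'x|\le\delta]>\varepsilon$ then have
total probability greater than $\varepsilon$. By (M1), they include a basis
$(a_i)$ of $M_d(\Q)$. By (M1) again, for each $i$ there is a basis $(a'_{ij})_j$,
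made of values of $\gamma'$, such that $|Ua_iha'_{ij}x|\le\delta$.

We now apply Cramer's rule, in the manner of \cite{hll}, Section 3. The $d^4$
tensors $a_i\otimes a'_{ij}$ are linearly independent, and their coordinates are
integers bounded by $B^2$. Let $\Delta\le B_1$ be the modulus of their
determinant. Each $\Delta\,E_{ij}\otimes E_{kl}$ is an integer combination of
these tensors, the moduli of the coefficients having a sum at most $B_1$. Apply
the homomorphism $a\otimes a'\mapsto Uaha'x$. Since $E_{ij}hE_{kl}=h_{jk}E_{il}$,
we obtain
$$|h_{jk}\,\Delta\,UE_{il}x|\le B_1\delta\qquad\mbox{for all }i,j,k,l .$$
Lemma II.2, applied to each coordinate, gives
$|\Delta\,UE_{il}x|\le dB_1\delta/\|h\|$. So $UE_{il}x$ is within
$dB_1\delta/(\Delta\|h\|)$ of a point of $\Delta^{-1}\Z^d/\Z^d$. Consequently
there are homomorphisms $z_0:M_d(\Z)\to\Delta^{-1}\Z^d/\Z^d$ and
$z_1:M_d(\Z)\to\R^d$ such that, for $a\in M_d(\Z)$,
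$$Uax=z_0(a)+z_1(a)\ \ \mbox{in }\T^d,\qquad
|z_1(a)|\le\frac{d^2B_1\delta\,\|a\|}{\Delta\|h\|}.$$
If $|U\gamma h\gamma'x|\le\delta$, then (\ref{small}) yields
$$|z_0(\gamma h\gamma')|\le\delta+d^2B^2B_1\delta/\Delta<1/\Delta ,$$
so that $\gamma h\gamma'\in\ker z_0$. By (M2), applied conditionally on
$\gamma'$, this has probability at most
$\P[\gamma\gamma'\in\ker z_0]+\varepsilon$. Finally, if
$\gamma\gamma'\in\ker z_0$, then
$|U\gamma\gamma'x|\le|z_1(\gamma\gamma')|\le e^w\delta/\|h\|$. \fdem

Notice that the size of $U$ plays no part. This allows us to delete a small
factor placed between very large ones.

\bigskip
{\bf III. REPULSION FROM THE ORIGIN}

This section is devoted to the following statement.

{\bf Theorem III.1.} {\it There exist $\eta>0$, $\delta>0$ and an infinite set
$\cal N$ of integers such that, for $n\in\cal N$ and $\dep(x)\le n^{1/2}$, we
have $\P[\,|W_nx|>\delta]\ge\eta$.}

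{\bf III.1. Choice of the times.} For $0<u\le1$ and $i\ge0$, set
$$Q(u)=\inf\{t\ge0:\P[N_1>t]\le u\},\qquad Q_i=\max\bigl(1,Q(2^{-i})\bigr).$$
Apart from (\ref{tail}), Conditions {\it (i)} and {\it (ii)} are used only in the
next lemma.

{\bf Lemma III.1.} {\it There exist an integer $\kappa\ge1$ and infinitely many
integers $I$, called good, with the following property. For every $j<I$ such that
$Q_{j+1}>2^{0.9I}$, there is $i<j$ such that}
$$Q_i\ge2^{I/25}\qquad\mbox{and}\qquad Q_{j+1}\le\kappa\,2^{I-i}Q_i .$$

{\bf Proof.} Under {\it (ii)}, the ratios $Q_{i+1}/Q_i$ are bounded. Every large
$I$ is then good, with $i=j-1$ and a suitable $\kappa$.

Under {\it (i)}, we have $Q_i=O(4^i)$, and we take $\kappa=8$. For $j\ge2$ put
$$f(j)=2^{-j}\max\{2^{-i}Q_i:\ j/3\le i<j\}.$$
This sequence is positive and bounded. Let $I$ be large and not good, and let
$j<I$ be an index for which the property fails. Since $Q_{j+1}>2^{0.9I}$, we have
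$j\ge0.44I$. Let $i$ realize the maximum in $f(j)$. If we had
$Q_{j+1}\le8\cdot2^{I-i}Q_i$, then we would also have
$Q_i\ge\frac18\,2^{i-0.1I}\ge2^{I/25}$, contrary to the choice of $j$. Hence
$Q_{j+1}>8\cdot2^{I+j}f(j)$. As $(I+1)/3\le j+1\le I$, it follows that
$$f(I+1)\ge2^{-I-1}\,2^{-j-1}Q_{j+1}>2f(j),\qquad\mbox{with }0.44I\le j<I .$$
Suppose that this holds for all large $I$. By induction, $\inf f>0$. Moreover
$\liminf f\ge2\liminf f$. This is impossible for a bounded sequence. \fdem

We fix the constants
$$m_0=\lceil2/\alpha\rceil,\qquad M=160\,\kappa\,(m_0+1),\qquad\eta=4^{-M}/10 .$$
The set $\cal N$ will consist of the integers $n=M2^I$ with $I$ good and large.

{\bf III.2. Windows and blocks.} The matrices $A_1,A_2,\dots$ will be called
{\it letters}. With $c$ as in Proposition II.1, put for $k\ge2$
$$r_k=\lceil(2\ln k)^{1/c}\rceil,\quad s_k=r_k^{2/\alpha},\quad
w_k=C_d\,r_{k+1}s_{k+1},\quad b_k=\lceil(r_ks_k)^3\rceil .$$
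These sequences are non-decreasing, each is equivalent to a constant times a
power of $\ln k$, and $w_k=o(b_k^{1/2})$.

Cut the sequence of letters into consecutive {\it cells} numbered $2,3,\dots$,
where cell $k$ has length $b_k$. From the beginning of cell $k$, mark
$\lfloor b_k/r_k\rfloor$ consecutive {\it slots} of length $r_k$. Such a slot is
{\it light} if all its letters have size at most $s_k$. For large $k$, by
(\ref{tail}), a slot fails to be light with probability at most $1/r_k$. There
are at least $(\ln k)^2$ slots in cell $k$. So we can fix $k_0$ such that:

-- the event $\Omega_0$ that every cell $k\ge k_0$ contains a light slot has
probability at least $1-\eta$;

-- for $k\ge k_0$, the distribution $\mu_{s_k}^{*r_k}$ is $k^{-2}$-mixing, and
$w_k+1\le b_k^{1/2}\le k^{1/2}$;

-- $\sum_{k\ge k_0}k^{-2}\le1/4$.

On $\Omega_0$, for $k\ge k_0$, the first light slot of cell $k$ is called its
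{\it window}. Let $\gamma_k$ be the product of the letters of this window. The
{\it block} $h_k$ is the product of the letters between the windows $k$ and
$k+1$. If $K=K(n)$ is the last cell contained in $[1,n]$, then $n\sim Kb_K$ and
$$W_n=h_-\,\gamma_{k_0}h_{k_0}\gamma_{k_0+1}\cdots h_{K-1}\gamma_K\,h_+ ,$$
where $h_-$ and $h_+$ collect the letters at both ends. Let $\cal G$ be the
$\sigma$-field generated by $\Omega_0$, the positions of the windows and the
letters outside the windows. On $\Omega_0$, conditionally on $\cal G$, the
$\gamma_k$ are independent with distributions $\mu_{s_k}^{*r_k}$.

An index $k$ is {\it regular} if the first slots of the cells $k$ and $k+1$ are
light. In this case $h_k$ is the product of the last $b_k-r_k$ letters of cell
$k$, and we use this as its definition outside $\Omega_0$ too. A regular index is
{\it ordinary} if
$$b_k^{1/2}\le N(h_k)\le k^{1/2}.$$
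The probability that $k$ is ordinary tends to $1$. For the upper bound, use
(\ref{tail}). For the lower bound, there are at most $(3e^{\sqrt{b_k}})^{d^2}$
matrices of size less than $b_k^{1/2}$, each of probability at most
$\lambda^{b_k-r_k}$. The events ``$k$ is ordinary'' are independent for indices
of the same parity. Thus the ordinary indices a.s.\ have density $1$, and we can
fix $D_0>0$ such that the event
$$\Omega_1=\Bigl[\,\forall k\ge k_0,\ \
D_0+\#\{k'\in[k_0,k[\ :k'\mbox{ ordinary}\}\ge2k^{1/2}\Bigr]$$
has probability at least $1-\eta$.

Let $\Omega_2(n)$ be the event on which the following three properties hold:

(a) the sum of the $N(h_k)$ over the ordinary $k\in[k_0,K[$ is at least
$\frac12Kb_K^{1/2}$;

(b) any $2b_K$ consecutive letters among the first $n$ include at most $m_0$
letters of size greater than $n^{1/2}$;

(c) the letters of the cells $2,\dots,k_0$, together with those from the
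beginning of cell $K$ up to time $n$, have total size at most $n^{1/2}$.

Its probability tends to $1$. For (a), this follows from the density of ordinary
indices. By (\ref{tail}), (b) fails with probability at most
$n(2b_Kn^{-\alpha/2})^{m_0+1}=o(1)$, and (c) fails with probability $o(1)$.

{\bf III.3. The large letters.} Enlarging the probability space, we write
$N(A_m)=Q(\zeta_m)$, where the pairs $(A_m,\zeta_m)$ are i.i.d.\ and $\zeta_m$ is
uniform on $]0,1[$. The letter $A_m$ has {\it rank} $i$ if
$2^{-i-1}<\zeta_m\le2^{-i}$. Its size is then between $Q(2^{-i})$ and $Q_{i+1}$.

Let $n=M2^I$ with $I$ large, and let $i<I$ satisfy $Q_i\ge2^{I/25}$. A regular
index $k<K$ is {\it of type $i$} if one letter of $h_k$ has rank $i$ and all the
others have size at most $n^{1/50}$. As $n^{1/50}<Q_i$, these other letters have
rank less than $i$. By (\ref{size}),
\begin{equation}\label{type}
N(h_k)\ge Q_i-2d\,b_K\,n^{1/50}\ge Q_i/2 .
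\end{equation}

{\bf Lemma III.2.} {\it Let $\Omega_3(n)$ be the event that the first $n$ letters
have rank less than $I$ and that, for every $i<I$ with $Q_i\ge2^{I/25}$, at least
$M2^{I-i}/40$ indices in $[K/2,K[$ are of type $i$. For large $I$, we have
$\P(\Omega_3(n))\ge5\eta$.}

{\bf Proof.} The first requirement has probability $(1-2^{-I})^n\ge4^{-M}$.
Condition on it. The first $n$ letters remain i.i.d., their sizes become
stochastically smaller, and each rank $i<I$ has probability at least $2^{-i-1}$.
So $k\in[K/2,K[$ is of type $i$ with probability at least
$$(1-1/r_k)^2\,(b_k-r_k)\,2^{-i-1}\,(1-b_kn^{-\alpha/50})\ge b_k2^{-i-2}.$$
For even $k$ these events are independent, and the corresponding $b_k$ have a sum
equivalent to $n/4$. The number of even indices of type $i$ in $[K/2,K[$ therefore
has a mean at least $M2^{I-i}/20$, and a variance not exceeding its mean. By
Chebyshev's inequality, it is less than $M2^{I-i}/40$ with probability at most
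$80\cdot2^{i-I}/M$. The sum of these bounds over $i<I$ is at most $1/2$. \fdem

{\bf III.4. Proof of Theorem III.1.} Consider the following procedure, which
depends only on the blocks $h_k$, $k_0\le k<K$. Start with the {\it level}
$D=D_0$. A block $h_k$ may be removed when $D\ge N(h_k)+w_k$, and the level then
becomes $D+N(h_k)-w_k$.

Let $n=M2^I$ with $I$ good and large. We claim that, on
$\Omega_0\cap\Omega_1\cap\Omega_2(n)\cap\Omega_3(n)$, {\it all the blocks can be
removed, and the final level is at least $\frac14Kb_K^{1/2}$.}

First remove the ordinary blocks, by increasing index. Each removal raises the
level by at least $1$, and $N(h_k)+w_k\le2k^{1/2}$. So these removals are allowed
on $\Omega_1$. From now on, let $\Sigma$ be the total size of the blocks already
removed. By (a), $\Sigma\ge\frac12Kb_K^{1/2}$, whereas the sum of all the $w_k$
is at most $Kw_K\le\Sigma/2$. Hence the level remains at least $\Sigma/2$, and any
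block of size at most $\Sigma/2$ may be removed.

Treat the remaining blocks in increasing order of the largest rank of their
letters. Let $h_k$ be the next one, and let $j<I$ be this largest rank. By (b),
$$N(h_k)\le m_0Q_{j+1}+2b_Kn^{1/2}\le(m_0+1)\max\bigl(Q_{j+1},2^{0.9I}\bigr).$$
If $Q_{j+1}\le2^{0.9I}$, this is at most $\Sigma/2$, because
$Kb_K^{1/2}=n^{1-o(1)}$. Otherwise, take $i<j$ as in Lemma III.1. All the blocks
of type $i$ have already been removed. By (\ref{type}) and the definition of
$\Omega_3(n)$,
$$\Sigma\ge\frac{M}{80}\,2^{I-i}Q_i\ge\frac{M}{80\kappa}\,Q_{j+1}
=2(m_0+1)Q_{j+1}\ge2N(h_k).$$
The claim is proved.

Let $\Omega^*\in\cal G$ be the event that $\Omega_0$ holds, that
$N(h_-)+N(h_+)\le n^{1/2}$, and that the conclusion of the claim holds. We have
shown that $\P(\Omega^*)\ge3\eta-o(1)\ge2\eta$.

On $\Omega^*$, condition on $\cal G$ and fix an admissible order of removal. At
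each step apply Theorem II.1 to $\gamma_kh_k\gamma_{k+1}$, conditionally on the
other windows, with $\varepsilon=k^{-2}$. The factors on the left form the matrix
$U$, and those on the right are absorbed in the point $x$. Putting
$W'=h_-\gamma_{k_0}\gamma_{k_0+1}\cdots\gamma_Kh_+$, we obtain
$$\P[\dep(W_nx)\ge D_0\mid{\cal G}]\le
\P\bigl[\dep(W'x)\ge\tfrac14Kb_K^{1/2}\mid{\cal G}\bigr]
+2\sum_{k\ge k_0}k^{-2}.$$
If $\dep(x)\le n^{1/2}$, then (\ref{size}) gives
$$\dep(W'x)\le n^{1/2}+2d\,(n^{1/2}+Kw_K)=o(Kb_K^{1/2}).$$
So the first term on the right vanishes for large $n$. It follows that
$\P[\dep(W_nx)<D_0]\ge\frac12\P(\Omega^*)\ge\eta$, and we take
$\delta=e^{-D_0}$. \fdem

\bigskip
{\bf IV. ATTRACTION TO THE ORIGIN}

We now construct the distribution of Part (B). It is defined by stages, the
matrices of each stage being adapted to all the preceding ones. This is a usual
scheme for heavy-tailed examples, see e.g.\ \cite{fhtv}. To keep a polynomial
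moment, however, we must allow many matrices of one stage to occur before the next
stage appears. They will carry a random walk on a finite abelian group, and $W_n$
will map a chosen point close to $0$ as long as this walk avoids the neutral
element. In this section, $C$ denotes various constants depending only on $d$.

{\bf IV.1. Two arithmetic lemmas.}

{\bf Lemma IV.1.} {\it There exists $\Phi\in\SL_d(\Z[t])$ such that
$\Phi(t)\equiv t\,{\rm Id}$ modulo $t^d-1$.}

{\bf Proof.} Over $\Z[t]/(t^d-1)$, the matrix $t\,{\rm Id}$ is the product, for
$1\le i<d$, of the diagonal matrices with entries $t^i,t^{-i}$ in the places
$i,i+1$ and $1$ elsewhere. By Whitehead's lemma, each of these is a product of
elementary matrices. Elementary matrices lift to $\SL_d(\Z[t])$. \fdem

Given $r\ge1$, let $V=(\Z/d\Z)^r$. Its elements are written
$v=(v_0,\dots,v_{r-1})$ with $0\le v_j<d$. For $i\le r$, let $V_i$ be the
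subgroup of order $d^i$ defined by $v_j=0$ for $j\ge i$. We put
$t^v=\prod_jt_j^{v_j}$. The quotient of $\Z[t_0,\dots,t_{r-1}]$ by the relations
$t_j^d=1$ is the group ring $\Z[V]$, with basis $(t^v)_{v\in V}$. A polynomial is
said to be {\it centred} if the coefficient of $1$ in its image in $\Z[V]$ is
zero.

Given $q\ge2$, the {\it weight} $[f]$ of a polynomial $f$ is obtained by
replacing each coefficient by its modulus and each variable by $2q$. For a
polynomial matrix $P$, put $[P]=\max_i\sum_j[P_{ij}]$. This quantity is
submultiplicative, and it equals $\|P\|$ if $P$ is constant.

{\bf Lemma IV.2.} {\it Let $q\ge2$, $r\ge1$, $\theta\in q^{-1}\Z$ and
$\delta=q^{-d^r}$. There exist positive integers $a=(a_0,\dots,a_{r-1})$ and
$q'$, and a number $\theta'\in q'^{-1}\Z$, such that

(1) $d^{2r}\ln q\le\ln q'\le2d^{2r}\ln q$, and $\ln a^v\le2d^{i-r}\ln q'$ for
$v\in V_i$;

(2) $|\theta'-\theta|\le\delta$;

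(3) $\dist(f(a)\theta',\Z)\le\delta\,[f]$ for every centred polynomial $f$.}

{\bf Proof.} Define
$$a_0=1+q^{d^r+r},\qquad a_{j+1}=1+\frac{a_j^d-1}{q}\quad(0\le j<r),\qquad
q'=a_r .$$
By induction, $a_j$ is an integer congruent to $1$ modulo $q^{d^r+r-j}$. Moreover
$a_j^d/q\le a_{j+1}\le a_j^d$.

For $l=\sum_jv_jd^j<d^r$ write $m_l=a^v$, and put $m_{d^r}=q'$. Each ratio
$m_{l+1}/m_l$ has the form $a_j/\prod_{i<j}a_i^{d-1}$ with $0\le j\le r$. By
induction on $j$, this is at least $a_0q^{-j}\ge1/\delta$. In particular
$q'\ge\delta^{-d^r}$. We also have $q'\le a_0^{d^r}$, $a^v\le a_0^{d^i}$ for
$v\in V_i$, and $\ln a_0\le2d^r\ln q$. This gives {\it (1)}.

Let $y_0=\theta$. For $1\le l\le d^r$, let $y_l$ be a point of $m_l^{-1}\Z$
nearest to $y_{l-1}$. Put $\theta'=y_{d^r}$. For $l<d^r$,
$$|\theta'-y_l|\le\sum_{l'>l}\frac1{2m_{l'}}\le\frac1{m_{l+1}}
\le\frac\delta{m_l}.$$
This proves {\it (2)}, and also $\dist(a^v\theta',\Z)\le\delta$ for $v\ne0$.

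Let $f$ be centred. In any monomial containing $t_j^d$, replace this factor by
$1-q+qt_{j+1}$, with the convention $t_r=0$. This lowers the degree of the
monomial, and it does not increase the weight, since $q-1+2q^2\le(2q)^d$. It
preserves $f(a)$ modulo $q'$. It also preserves the image of $f$ in $\Z[V]$
modulo $q$. After finitely many such steps we get
$$f(a)\equiv\sum_{v\in V}c_va^v\pmod{q'},\qquad\sum_v|c_v|\le[f],\qquad
q\mid c_0 .$$
As $c_0\theta\in\Z$, we have $\dist(c_0\theta',\Z)\le|c_0|\delta$. As
$q'\theta'\in\Z$, {\it (3)} follows. \fdem

{\bf IV.2. Definition of $\mu$.} Start with $q_0=2$ and $\theta_0=1/2$. At
{\it stage} $k\ge1$, apply Lemma IV.2 to $q_{k-1}$, $r_k=k^2+k$ and
$\theta_{k-1}$. This gives $\delta_k$, $a_{(k)}$, $q_k$ and $\theta_k$. We have
$\delta_1\le1/16$ and $\delta_{k+1}\le\delta_k^2$. So $\theta_k$ converges to a
number $\theta\notin\Z$, and $|\theta-\theta_k|\le2\delta_{k+1}$. Set
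$x_0=(\theta,0,\dots,0)\in\T^d$.

Put $j_0=0$ and $j_k=1^2+\dots+k^2$. By Lemma IV.2, the sequence
$d^{-j_k}\ln q_k$ is increasing, and
\begin{equation}\label{qk}
\ln q_k\le d^{\,2j_k+Ck^2},\qquad
\ln(1/\delta_k)=d^{\,k^2+k}\ln q_{k-1}\ge d^{\,j_k}\ln2 .
\end{equation}
Each integer $j\ge1$ is uniquely of the form $j=j_{k-1}+i-k=j_k+i-r_k$ with
$k\ge1$ and $k<i\le r_k$. We then write $j=(k,i)$.

A step of the walk is drawn as follows. First draw a {\it label} $J\ge0$ with
$\P[J\ge j]=d^{-j}$.

-- If $J=0$, choose uniformly among the matrices ${\rm Id}\pm E_{ll'}$, $l\ne l'$,
and the translations by $\pm x_0$. This step has stage $0$.

-- If $J=(k,i)$, choose a uniform $v\in V_i$ and an independent uniform sign, and
take the linear map $\Phi(a_{(k)}^v)^{\pm1}$. This step has stage $k$ and
{\it mark} $\pm v\in(\Z/d\Z)^{r_k}$.

The resulting distribution $\mu$ is symmetric, and its support generates the group
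in (B). Its entropy is finite, since the label $j=(k,i)$ gives at most $2d^i$ maps
and $i\le Cj^{2/3}$. By Lemma IV.2 and (\ref{qk}), these maps have size
\begin{equation}\label{letter}
N\le C\,d^{\,i-r_k}\ln q_k=C\,d^{\,j-j_k}\ln q_k\le C\,d^{\,2j+Cj^{2/3}} .
\end{equation}
Therefore $\E[N_1^p]<+\infty$ for every $p<1/2$.

{\bf IV.3. Convergence.}

{\bf Theorem IV.1.} {\it For this distribution, $\sum_n|W_nx_0|<+\infty$ a.s.}

{\bf Proof.} Let $\tau_j$ be the first time at which the label exceeds $j$, so
that $\E[\tau_j]=d^{j+1}$. Put $\sigma_k=\tau_{j_k}$. These times are a.s.\ finite
and tend to infinity. For $\sigma_{k-1}\le n<\sigma_k$, the highest stage among
the first $n$ steps is $k$. We then denote by $v(n)$ the sum of the marks of those
of these steps which have stage $k$.

We first show that a.s.\ $v(n)\ne0$ for all large $n$. Fix $j=(k,i)$ and consider
the times $n$ at which the largest label so far is $j$. Conditionally on the
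labels, $v(n)$ is uniform on $V_i$ at each of these times. The first of them is
the time of a step of stage $k$, and $v(n)$ changes only at such steps. By Wald's
identity, the mean number of steps of stage $k$ before $\tau_j$ is at most
$d^{j+1}d^{-j_{k-1}-1}=d^{i-k}$. So $v(n)$ vanishes at one of these times with
probability at most $d^{i-k}d^{-i}=d^{-k}$. Stage $k$ has $k^2$ labels, and
$\sum_kk^2d^{-k}<+\infty$. The Borel--Cantelli lemma gives the assertion.

Next we bound weights. Fix $k$, and compute weights with $q=q_{k-1}$. To a step of
stage less than $k$, associate its linear part, viewed as a constant polynomial
matrix. To a step of stage $k$, associate $\Phi(t^v)^{\pm1}$, whose weight has a
logarithm at most $Cr_k\ln q_{k-1}$. Let $S_k$ be the sum of the logarithms of the
weights of the matrices associated with the steps $n<\sigma_k$. All these
logarithms are non-negative. By (\ref{letter}), a stage $l\ge1$ contributes at
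most $Cl^2d^{-j_l}\ln q_l$ to $\E[N_1]$. Wald's identity and (\ref{qk}) give
\begin{align*}
\E[S_k]&\le C\,d^{\,j_k}\Bigl(1+\sum_{1\le l<k}l^2d^{-j_l}\ln q_l
+r_k\,d^{-j_{k-1}}\ln q_{k-1}\Bigr)\\
&\le C\,k^3d^{\,k^2}\ln q_{k-1}=C\,k^3d^{-k}\ln(1/\delta_k).
\end{align*}
By (\ref{qk}), we also have $\sum_k\delta_k^{1/4}\E[\sigma_k]<+\infty$. From
Markov's inequality and the Borel--Cantelli lemma, a.s.\ for all large $k$,
$$e^{S_k}\le\delta_k^{-1/2},\qquad\sigma_k\le\delta_k^{-1/4}.$$

Now let $k$ be large and $\sigma_{k-1}\le n<\sigma_k$. Let $P$ be the product of
the polynomial matrices associated with the first $n$ steps. Then
$W_n=P(a_{(k)})$ and $[P]\le e^{S_k}$. By Lemma IV.1, the image of $P$ over
$\Z[V]$ is $t^{v(n)}$ times an integer matrix. As $v(n)\ne0$, the entries of $P$
are centred. Moreover $\|W_n\|\le e^{S_{k+1}}$, because the first $n$ steps have
stage at most $k$. Lemma IV.2 yields
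$$|W_nx_0|\le\delta_k[P]+\|W_n\|\,|\theta-\theta_k|
\le\delta_k^{1/2}+2\delta_{k+1}^{1/2}\le3\delta_k^{1/2}.$$
The sum over these values of $n$ is at most $3\delta_k^{1/4}$, which is summable
in $k$. \fdem

\bigskip
{\bf V. PROOF OF THEOREM I}

To use Theorem III.1, we show that a non-atomic ergodic stationary measure other
than the Haar measure forces points to coalesce, up to torsion. This rests on the
following result of Frisch and Vigdorovich (\cite{fv}, Theorem 1.5 and Corollary
1.6). We give their argument, in order to make clear that the support of $\bar\mu$
need not generate $\Gamma$ as a semigroup.

{\bf Proposition V.1.} {\it Under $({\cal Z})$, every $\bar\mu$-stationary
probability measure $\rho$ on $\T^d$ is $\Gamma$-invariant. It is the sum of a
multiple of the Haar measure and of a measure carried by the rational points.}

{\bf Proof.} We use the following theorem (\cite{bflm}, \cite{hs}; see
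\cite{hll}, Theorem 1.1). {\it Suppose that the support of a finitely supported
distribution on $\SL_m(\Z)$ generates a group which is strongly irreducible on
$\R^m$ and has connected Zariski closure. Then the associated walk on $\T^m$,
issued from any non-rational point, converges in distribution to the Haar
measure.}

Take $F$ as in Section II.1. Apply this theorem to the maps $Y\mapsto AYA'$ of the
torus $M_d(\T)$, with $A,A'$ independent and uniform on $F$. Let $\pi_m$ be the
distribution of a product of $2m$ independent uniform elements of $F$. As the
trace is invariant under cyclic permutations, we get
\begin{equation}\label{weyl}
\lim_m\int e^{2i\pi\tr(\gamma Y)}\,d\pi_m(\gamma)=0\quad
\mbox{for every non-rational }Y\in M_d(\T).
\end{equation}
By the maximum principle, a stationary probability measure on a countable
$\Gamma$-set is invariant and carried by finite orbits. The map
$x\mapsto\{\xi\in\Q^d:\langle\xi,x\rangle\in\Q\}$ is equivariant and takes
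countably many values. By $({\cal Z})$, its value is therefore $\Q^d$ or $\{0\}$
for $\rho$-a.e.\ $x$. The first case is that of the rational points, and the
restriction of $\rho$ to them is invariant. It remains to prove that $\rho$ is the
Haar measure when the second case holds a.e.

Let $X$ have distribution $\rho$ and be independent of the walk. For continuous
$\varphi$, the bounded martingale $\varphi_n=\int\varphi(W_nx)\,d\rho(x)$
satisfies $\lim_n\E|\varphi_{n+m}-\varphi_n|=0$ for every $m$. Restrict this
expectation to the event $[A_{n+1}\cdots A_{n+m}=\gamma]$. We see that
$W_n\gamma X$ converges in distribution to $\rho$, for every product $\gamma$ of
elements of $F$.

Let $\xi\ne0$ be an integer row vector. Let $Y$ be a limit in distribution of a
subsequence of the random matrices $X(\xi W_n)\in M_d(\T)$. For every such
$\gamma$, the variable $\tr(\gamma Y)$ is distributed as $\xi X$. Taking
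$\gamma={\rm Id}$ shows that $Y$ is a.s.\ non-rational. Integrating against
$\pi_m$ and using (\ref{weyl}), we obtain $\E[e^{2i\pi\xi X}]=0$. \fdem

{\bf Proposition V.2.} {\it Assume $({\cal Z})$. Let $\nu$ be an ergodic
$\mu$-stationary measure other than the Haar measure. Let $X,X'$ have distribution
$\nu$ and be independent of each other and of the walk. Then $W_n(X-X')$ converges
in distribution to a measure carried by the rational points.}

{\bf Proof.} Let ${\cal F}_n=\sigma(g_1,\dots,g_n)$. The measures
$\nu_n=g_1\cdots g_n\nu$ form a martingale, and converge weakly a.s.\ to a random
probability measure $\nu_\infty$ with mean $\nu$. We have
$\nu_\infty=g_1\cdots g_n\nu_\infty^{(n)}$, where $\nu_\infty^{(n)}$ is a copy of
$\nu_\infty$ independent of ${\cal F}_n$.

Let $\rho_\infty$ be the image of $\nu_\infty\otimes\nu_\infty$ under
$(x,x')\mapsto x-x'$, and let $\rho=\E[\rho_\infty]$. The distribution of
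$W_n(X-X')$ is the image of $\E[\nu_n\otimes\nu_n]$ under the same map, so it
converges to $\rho$. Moreover $\E[\rho_\infty\mid{\cal F}_n]=W_n\rho$. Hence
$\rho$ is $\bar\mu$-stationary. By Proposition V.1 we have $W_n\rho=\rho$, and
therefore $\rho_\infty=\rho$ a.s.

The Fourier coefficients of $\rho_\infty$ are the squared moduli of those of
$\nu_\infty$. If $\rho$ were the Haar measure, so would be $\nu_\infty$ and $\nu$.
Thus $\rho$ has atoms, by Proposition V.1, and the atomic part $\nu_\infty^a$ of
$\nu_\infty$ is a.s.\ non-zero. Its mean is stationary and dominated by $\nu$. By
ergodicity, this mean equals $c'\nu$ with $c'>0$. Then
$\E[\nu^a_\infty\mid{\cal F}_n]=c'\nu_n$, and in the limit
$\nu_\infty^a=c'\nu_\infty$. So $\nu_\infty$ is purely atomic, and so is $\rho$.
By Proposition V.1, $\rho$ is carried by the rational points. \fdem

{\bf Proof of Theorem I.} (A) Let $\nu$ be ergodic. Suppose first that it has
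atoms. By stationarity, the finite set of its atoms of maximal mass is preserved
by $\mu$-a.e.\ $g$, hence by $H$. The uniform measure on an $H$-orbit in this set
is stationary and dominated by a multiple of $\nu$, so it equals $\nu$.

Suppose now that $\nu$ is non-atomic and is not the Haar measure. Take $\eta$,
$\delta$ and $\cal N$ from Theorem III.1. Let $\rho$ be the limit in Proposition
V.2, and choose an integer $q\ge1$ such that $\rho\{x:qx=0\}>1-\eta$. Then
$\Theta=q(X-X')$ satisfies
$$\limsup_n\P[\,|W_n\Theta|\ge\delta]<\eta .$$
On the other hand, $\Theta\ne0$ a.s.\ since $\nu$ is non-atomic, and $\Theta$ is
independent of the walk. For $n\in\cal N$, Theorem III.1 gives
$$\P[\,|W_n\Theta|>\delta]\ge\eta\,\P[\dep(\Theta)\le n^{1/2}],$$
and the right-hand side tends to $\eta$. This contradiction proves the
classification. Stiffness follows by the Krein--Milman theorem.

(B) Take $\mu$ and $\theta$ as in Section IV.2. We have $x_0\ne0$ and
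$W_nx_0\to0$ a.s. So the orbit of $x_0$ under $\SL_d(\Z)$ is infinite, and
$\theta$ is irrational. Since $u_m\in\{0,\pm x_0\}$, Theorem IV.1 shows that
$$g_1\cdots g_n(0)=u_1+W_1u_2+\dots+W_{n-1}u_n$$
converges a.s.\ to a random point $Z$. Let $\nu$ be its distribution. We have
$Z=g_1\cdots g_nZ_n$, where $Z_n$ has distribution $\nu$ and is independent of
${\cal F}_n$. Therefore $\nu$ is stationary, and $g_1\cdots g_n\nu$ is the
conditional distribution of $Z$ given ${\cal F}_n$. By the martingale convergence
theorem, $g_1\cdots g_n\nu\to\delta_Z$ a.s.

If $\nu$ had atoms, those of maximal mass would form a finite set invariant under
the translation by $x_0$. This is impossible, as $\theta$ is irrational. If $\nu$
were invariant, it would be equal to $\delta_Z$ a.s., and would have an atom. So
$\nu$ is non-atomic and is not invariant. \fdem

\end{document}
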